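\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\P}{{\bf P}}
\newcommand{\E}{{\bf E}}
\newcommand{\Var}{{\bf Var}}
\newcommand{\eps}{\epsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Maj}{Maj}

\begin{document}

\title{Majority Dynamics Reaches Unanimity from Any Bias\\ on Trees of Even Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The voters of a social network start with independent opinions, each correct with probability $p>1/2$. They then repeatedly adopt the majority opinion of their neighbors, tossing a fair coin in case of a tie. We ask how large $p$ must be for the correct opinion to take over.

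We prove that on the regular tree of any even degree $d\ge4$, every $p>1/2$ suffices: almost surely each voter is eventually correct forever. This holds for synchronous updates, where it was posed as an open problem by Kanoria and Montanari, and for asynchronous updates, where it is the conjecture that zero-temperature Glauber dynamics on these trees has critical density $1/2$. The statement is false for $d=3$.

No symmetry is needed for information to aggregate. On any locally tree-like network whose degrees are even, bounded and at least four, an arbitrarily small bias makes almost all voters correct within a bounded number of rounds. Random regular graphs of fixed even degree $d\ge 4$, and good expanders of even degree and large girth, reach full unanimity in logarithmic time.
\end{abstract}

\section{Introduction}

Condorcet's jury theorem~\cite{Condorcet} says that a slight tendency of independent individuals to be right is enough for a large electorate to be right almost certainly. The theorem relies on someone who counts all the votes. In a social network each person hears only a few friends, and one would like to know whether such local exchanges can do the counting by themselves.

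Mossel, Neeman and Tamuz~\cite{MNT} studied this question for majority dynamics and obtained two kinds of positive answer. On networks with enough symmetry, a general election held after the exchanges still finds the better alternative, however small the initial bias. On expanders the exchanges alone produce unanimity, provided that the bias exceeds a threshold depending on the degree. They remarked that their threshold might not be tight.

We show that for even degrees and fair tie-breaking, on trees and on tree-like expanders, the threshold is zero. Voters with as few as four friends each can turn an arbitrarily small bias into unanimity.

\subsection{Model}

The voters are the vertices of a graph $G=(V,E)$ of bounded degree. The opinion of $v$ at time $t$ is $X_v(t)\in\{-1,+1\}$, and $+1$ is the correct one. The initial opinions are independent and equal $+1$ with probability $p$. When a voter updates, she adopts the opinion held by most of her neighbors. If they are evenly split, she tosses a fair coin.

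In the \emph{synchronous} dynamics all voters update at every positive integer time. In the \emph{asynchronous} dynamics each voter updates at the rings of her own Poisson clock. The latter is the zero-temperature Glauber dynamics of the Ising model. All our results hold for both.

\subsection{Overview of the results}

\subsubsection{Regular trees}

For an infinite graph $G$, let $p_c(G)$ be the infimum of those $p$ for which almost surely every voter is eventually correct forever. Symmetry between the two opinions gives $p_c(G)\ge1/2$. Our main result, Theorem~\ref{thm:tree}, is that the $d$-regular tree $\T_d$ satisfies
\[
p_c(\T_d)=1/2\qquad\text{for every even } d\ge4 .
\]
Neither condition on $d$ can be dropped. On $\T_2=\Z$ the dynamics preserves the density of each opinion, and $p_c(\T_3)>1/2$ by~\cite{Howard,KM}.

\subsubsection{Aggregation without symmetry}

Theorem~\ref{thm:unimodular} treats all unimodular random trees with bounded, positive, even degrees. It shows that the density of wrong opinions tends to zero for every $p>1/2$, with the line $\Z$ as the only exception. It follows that on large finite networks with few short cycles and even degrees between $4$ and $\Delta$, all but an $\eps$ fraction of the voters are correct at a time that depends only on $\Delta$, $p$ and $\eps$. The network need not have any automorphisms or any expansion.

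\subsubsection{Unanimity on expanders}

With expansion, the remaining wrong opinions disappear. Theorem~\ref{thm:expander} gives unanimity in time $O(\log n)$, for every $p>1/2$, on random $d$-regular graphs of any fixed even degree $d\geq4$. It also covers tree-like $\lambda$-expanders of such degrees with $\lambda<d/2$.

\subsubsection{The method and its limits}

The proof has three steps. First, on a tree with even degrees the dynamics has no local traps. If some finite change of opinions would reduce the number of disagreeing edges, then a sequence of lucky coin tosses leads to such a reduction. At late times the configuration is therefore locally a ground state. For a ground state, the recursive majority of the opinions at depth $j$ in a branch of the tree changes at most once as $j$ grows.

Second, we fix all the randomness other than the initial opinions. The recursive majorities become monotone Boolean functions, and for most $p$ their total influence is bounded. An initial opinion that influences the recursive majority of a branch must influence the voters at many depths of that branch. A counting argument then shows that it can do so in at most two disjoint branches near a typical vertex.

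Third, a further $D$ levels of majority applied to such functions make every individual influence small when $D$ is large. A Boolean function with bounded total influence and small individual influences is nearly constant, and since $p>1/2$ the constant is $+1$.

The time bound that this argument yields grows extremely fast as $p\downarrow1/2$. We do not treat the unbiased case $p=1/2$, odd degrees, or the lattice $\Z^d$.

\subsection{Related work}

The unanimity theorem of~\cite{MNT} requires a bias of order $d^{-1/2}$ on $d$-regular expanders. For expanders of large girth, the same paper lowers this to $d^{-\beta}$ for any $\beta>0$ and $d$ large, using the work of Kanoria and Montanari~\cite{KM}. The latter proved for the synchronous dynamics that $p_c(\T_d)-1/2$ decays faster than any power of $d$. By evaluating a recursion numerically they also obtained positive lower bounds for $d=3,5,7$. Their simulations on random regular graphs indicated a zero threshold for all even degrees, and they left a rigorous explanation as an open problem. They also conjectured that random regular graphs have a sharp threshold for consensus, which Theorem~\ref{thm:expander} confirms for even $d\ge4$.

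For the asynchronous dynamics, Howard~\cite{Howard} proved that $p_c(\T_3)>1/2$, and the work of Caputo and Martinelli~\cite{CM} implies that $p_c(\T_d)\to1/2$ as $d\to\infty$. Tessler~\cite{Tessler} showed that for even $d$ and $p=1/2$ some voters never settle. Damron and Sen~\cite{DS} made a detailed study of $\T_3$, and they record the prediction $p_c(\T_d)=1/2$ for even $d\ge4$ as open. The case $d=4$ is posed as a conjecture of Morris in~\cite[Appendix B]{QED}. It is the counterpart on trees of the folklore conjecture that $p_c(\Z^d)=1/2$ for $d\ge2$. There it is known that $p_c(\Z^d)<1$~\cite{FSS} and that $p_c(\Z^d)\to1/2$~\cite{Morris}.

On finite random graphs, the results we know that allow a vanishing bias need the degree to grow. Goel and Sah~\cite{GS} recently proved unanimity from an unbiased start on Erd\H{o}s--R\'enyi graphs of average degree at least $n^\eps$. At positive temperature, Li and Sly~\cite{LS} prove rapid phase ordering on random regular graphs from a bias that tends to zero as the degree and the rescaled inverse temperature grow.

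The tie-breaking rule matters. In~\cite{MNT} ties are avoided by adding or removing a self-loop, so that on a simple graph a tied voter keeps her opinion. Under that rule, Benjamini, Chan, O'Donnell, Tamuz and Tan~\cite{BCOTT} showed that random $4$-regular graphs fail to reach unanimity for $1/3<p<2/3$.

We borrow several ideas. Viewing the dynamics as a fair monotone function, and applying influence inequalities to it, comes from~\cite{MNT}. The inequality we use is Friedgut's junta theorem~\cite{Friedgut}, a descendant of the theorem of Kahn, Kalai and Linial~\cite{KKL}. The energy estimate of Lemma~\ref{lem:energy} is due to Nanda, Newman and Stein~\cite{NNS} in the asynchronous case, and to~\cite{BCOTT}, following Goles and Olivos~\cite{GO}, in the synchronous case. Our recursive majorities are the messages of the min-sum algorithm~\cite{MM}. Lemma~\ref{lem:forks} is a weighted form of the trifurcation count of Burton and Keane~\cite{BK}. Finally, passing through random regular graphs to remove the last wrong opinions on the tree follows~\cite[Lemma 1.2]{KM}.

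\section{Definitions and results}

\subsection{Majority dynamics}

All graphs have bounded degrees, and all degrees are positive and even. We write $N_v$ for the set of neighbors of $v$, and $B(v,r)$ for the ball of radius $r$ around $v$. Under $\P_p$, the initial opinions $x_v=X_v(0)$ are independent with $\P_p(x_v=+1)=p$.

We realize an update as follows. The voter discards one neighbor, chosen uniformly at random, and adopts the majority opinion of the others. A strict majority among all her neighbors has a margin of at least two, so it is unaffected. In a tie, she adopts the opposite of the discarded opinion, which is a fair coin toss. This is therefore the rule described in the introduction. In the synchronous dynamics, the updates at time $t$ use the opinions at time $t-1$. In the asynchronous dynamics, the clocks are independent and have rate one.

The \emph{schedule} $\omega$ consists of the update times and the discarded neighbors. It is independent of $x=(x_v)_{v\in V}$. For almost every $\omega$, each $X_v(t)$ is a function of finitely many coordinates of $x$. Moreover, for fixed $t$, the probability that these coordinates and the relevant updates all lie in $B(v,r)$ tends to one as $r\to\infty$, uniformly over graphs of a given maximal degree. This is the standard finite speed of propagation; see, e.g.,~\cite{DS,TT}.

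Call a $\pm1$-valued function $f$ of $x$ \emph{monotone} if it is nondecreasing in each coordinate, and \emph{fair} if $f(-x)=-f(x)$. A majority of an odd number of monotone fair functions is monotone and fair. Hence, given $\omega$, every $X_v(t)$ is monotone and fair.

\begin{theorem}\label{thm:tree}
Let $d\ge4$ be even and let $p>1/2$. For synchronous or asynchronous majority dynamics on $\T_d$, almost surely every voter $v$ has $X_v(t)=+1$ for all sufficiently large $t$. Moreover, there is a constant $C=C(d,p)$ such that
\[
\P_p(X_v(t)=-1)\le Ce^{-t/4}\qquad\text{for all } t.
\]
\end{theorem}

\subsection{Locally tree-like networks}

A random rooted graph $(G,o)$ is \emph{unimodular} if it obeys the mass transport principle
\[
\E\sum_{v\in V}F(G,o,v)=\E\sum_{v\in V}F(G,v,o)
\]
for every nonnegative measurable $F$ that is invariant under isomorphisms. The principle continues to hold when $F$ also depends on marks whose conditional law is invariant, such as $x$ and $\omega$. Regular trees are unimodular, and so are local limits of finite graphs with a uniformly chosen root. See Aldous and Lyons~\cite{AL} for these facts.

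By a \emph{$\Delta$-even tree} we mean a unimodular random rooted tree whose degrees all lie in $\{2,4,\dots,\Delta\}$. Probabilities below include the randomness of the tree.

\begin{theorem}\label{thm:unimodular}
Let $(G,o)$ be a $\Delta$-even tree that is almost surely not the line $\Z$, and let $p>1/2$. Then, for either dynamics,
\[
\lim_{t\to\infty}\P_p(X_o(t)=-1)=0 .
\]
For given $\Delta$ and $p$, the convergence is uniform over all $\Delta$-even trees that have no vertices of degree two.
\end{theorem}

On $\Z$ an updating voter copies a random neighbor, so there $\P_p(X_o(t)=-1)=1-p$ for all $t$.

A sequence of finite graphs is \emph{locally tree-like} if, for each $r$, the fraction of vertices $v$ for which $B(v,r)$ contains a cycle tends to zero. This holds when the girth tends to infinity, and it holds in probability for random regular graphs. Let $S_t=\{v:X_v(t)=-1\}$.

\begin{corollary}\label{cor:finite}
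For every $\Delta$, $p>1/2$ and $\eps>0$ there is a $t_0$ with the following property. If $G_n=(V_n,E_n)$ is a locally tree-like sequence of graphs whose degrees are even and lie between $4$ and $\Delta$, then, for either dynamics and every $t\ge t_0$,
\[
\limsup_{n\to\infty}\frac{\E_p|S_t|}{|V_n|}\le\eps .
\]
\end{corollary}

\subsection{Unanimity results}

As in~\cite{MNT}, a $d$-regular graph is a \emph{$\lambda$-expander} if the second largest absolute eigenvalue of its adjacency matrix is at most $\lambda$.

\begin{theorem}\label{thm:expander}
Let $d\ge4$ be even and let $p>1/2$. Let $G_n$ be either
\begin{enumerate}
\item[(a)] a locally tree-like sequence of $d$-regular $\lambda$-expanders on $n$ vertices, with a fixed $\lambda<d/2$, or
\item[(b)] a uniformly random $d$-regular graph on $n$ vertices.
\end{enumerate}
Then there is a constant $C$, not depending on $p$, such that for either dynamics, with probability tending to one as $n\to\infty$, all voters hold the opinion $+1$ at all times $t\ge C\log n$.
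\end{theorem}

\section{Convergence to ground states}\label{sec:ground}

In this section $(G,o)$ is a $\Delta$-even tree. Balls of radius $r$ have at most $\Delta^{r+1}$ vertices. So for any nonnegative invariantly defined quantity $\varphi(v)$, mass transport gives
\begin{equation}\label{eq:ball}
\E\sum_{v\in B(o,r)}\varphi(v)=\E\big[|B(o,r)|\,\varphi(o)\big]\le\Delta^{r+1}\,\E\,\varphi(o).
\end{equation}

It is convenient to work with a process $Y$ in which neighbors never update at the same moment. In the asynchronous case put $Y=X$. In the synchronous case, choose one of the two proper colorings $c:V\to\{0,1\}$ uniformly and independently, and include it in $\omega$. Put $Y(0)=X(0)$, and for $t\ge1$ put
\[
Y_v(t)=\begin{cases}X_v(t)&\text{if } c(v)\equiv t\pmod 2,\\ X_v(t-1)&\text{otherwise.}\end{cases}
\]
Then $Y(t)$ is obtained from $Y(t-1)$ by updating the voters of color $t \bmod 2$. In both cases $Y_v(t)$ is a monotone fair function of $x$ given $(G,\omega)$, and
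\begin{equation}\label{eq:XY}
\P_p(X_o(t)=-1)\le2\,\P_p(Y_o(t)=-1).
\end{equation}

\subsection{Energy}

An edge \emph{disagrees} in a configuration $y\in\{-1,+1\}^V$ if its endpoints have different opinions. We call the number of disagreeing edges the \emph{energy}. It may be infinite, but its change under a modification of finitely many opinions is well defined. Flipping the opinion of $v$ changes the energy by the even integer
\[
h_v(y)=y_v\sum_{w\in N_v}y_w .
\]
An update flips $v$ if $h_v<0$, in which case we call the flip \emph{strict}. It flips $v$ with probability $1/2$ if $h_v=0$, and does nothing if $h_v>0$. Let
\[
H_p(t)=\E_p\,\big|\{w\in N_o: Y_w(t)\ne Y_o(t)\}\big| .
\]

\begin{lemma}\label{lem:energy}
The function $H_p$ is nonincreasing, and the expected total number of strict flips of $o$ is at most $\Delta/4$.
\end{lemma}

\begin{proof}
Fix $s<t$. For neighbors $a$ and $b$, let $\Phi(a,b)$ be the net decrease of $\one\{Y_a\ne Y_b\}$ caused by the updates of $a$ during $(s,t]$. It is integrable. Since neighbors do not update simultaneously, mass transport gives
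\[
H_p(s)-H_p(t)=\E_p\sum_{w\in N_o}\big(\Phi(o,w)+\Phi(w,o)\big)=2\,\E_p\sum_{w\in N_o}\Phi(o,w).
\]
A strict flip of $o$ contributes at least $2$ to the last sum, and any other update of $o$ contributes $0$. Both claims follow, since $0\le H_p\le\Delta$.
\end{proof}

Say that $y$ is \emph{$R$-stable at $o$} if no modification of the opinions in $B(o,R)$ lowers the energy. The next lemma is where fair tie-breaking and the parity of the degrees are essential.

\begin{lemma}\label{lem:stable}
For every $R$ there is a constant $C(\Delta,R)$ such that, for all $p$,
\[
\sum_{t=0}^\infty\P_p\big(Y(t)\text{ is not $R$-stable at }o\big)\le C(\Delta,R).
\]
\end{lemma}

\begin{proof}
Suppose that flipping a finite set $S$ lowers the energy of $y$. Since $S$ spans at most $|S|-1$ edges, the change in energy is
\[
\sum_{v\in S}h_v(y)-2\sum_{\{a,b\}\in E,\ a,b\in S}y_ay_b\ \ge\ \sum_{v\in S}h_v(y)-2(|S|-1).
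\]
The numbers $h_v(y)$ are even, so some $v\in S$ has $h_v(y)\le0$. If $h_v(y)=0$, flip $v$. Flipping $S\setminus\{v\}$ lowers the energy of the new configuration, and we repeat the argument with this set.

Thus, if $y$ is not $R$-stable at $o$, there are distinct vertices $v_1,\dots,v_j\in B(o,R)$ with the following property. When they are flipped in this order, each of $v_1,\dots,v_{j-1}$ is tied when its turn comes, and the flip of $v_j$ is strict.

Let $B=B(o,R+1)$ and $b=\Delta^{R+2}$, so that $j\le|B|\le b$. Condition on the tree and on the history up to time $t$, and suppose that $y=Y(t)$ is not $R$-stable at $o$. Divide $(t,t+2j]$ into $j$ slots of length two. Consider the event that, for every $i\le j$:
\begin{enumerate}
\item[(i)] during slot $i$, the vertex $v_i$ updates, and no vertex of $B$ updates more than once;
\item[(ii)] during slot $i$, a tie at $v_i$ is resolved by a flip, and a tie at any other vertex of $B$ is resolved without a flip.
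\end{enumerate}
Condition (i) always holds in the synchronous case. In the asynchronous case it holds for all $i$ with probability at least $e^{-2b^2}$. Given the update times, (ii) prescribes the results of at most $b^2$ fair coins. So the event has conditional probability at least $e^{-3b^2}$.

On this event a strict flip occurs in $B$ during $(t,t+2j]$. Indeed, otherwise the only changes in $B$ are the flips of $v_1,v_2,\dots$, in order, and then the update of $v_j$ in slot $j$ is a strict flip. Therefore
\[
\P_p\big(Y(t)\text{ is not $R$-stable at }o\big)\le e^{3b^2}\,\P_p\big(\text{a strict flip occurs in $B$ during }(t,t+2b]\big).
\]
Sum over $t$. Each strict flip is counted at most $2b$ times. By Lemma~\ref{lem:energy} and~\eqref{eq:ball}, the expected number of strict flips in $B$ is at most $b\Delta/4$.
\end{proof}

\subsection{Messages}

Let $e=(a,b)$ be a directed edge. The vertices \emph{behind} $e$ are those in the component of $a$ after the edge is deleted. The \emph{inputs} of $e$ are the directed edges $(a',a)$ with $a'\ne b$, and their number is odd. Define the \emph{messages} of a configuration $y$ by
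\[
M_e^0(y)=y_a,\qquad M_e^{j+1}(y)=\Maj\big(M_{e'}^j(y): e'\text{ is an input of }e\big).
\]
So $M^j_e$ is the recursive majority of the opinions of the vertices behind $e$ at distance exactly $j$ from $a$.

\begin{lemma}\label{lem:messages}
Suppose that $y$ is $R$-stable at $o$.
\begin{enumerate}
\item[(a)] For each $a\in N_o$, the sequence $M_{(a,o)}^0(y),\dots,M_{(a,o)}^R(y)$ changes value at most once.
\item[(b)] If $j\le R$ and $M^j_{(a,o)}(y)=+1$ for all $a\in N_o$, then $y_o=+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e=(a,b)$ and $s\in\{-1,+1\}$. Consider the modifications of $y$ that give $b$ the opinion $s$ and otherwise change only vertices behind $e$ at distance less than $j$ from $a$. Let $W_e^j(s)$ be the smallest resulting change in the number of disagreements, counting only $e$ and the edges behind it. Then $W_e^j(s)$ is nonincreasing in $j$, and
\begin{align*}
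W_e^0(s)&=\one\{y_a\ne s\}-\one\{y_a\ne y_b\},\\
W_e^{j+1}(s)&=\min_{s'=\pm1}\Big(\one\{s'\ne s\}+\sum_{e'\text{ input of }e}W_{e'}^j(s')\Big)-\one\{y_a\ne y_b\}.
\end{align*}
We claim that
\begin{equation}\label{eq:minsum}
W_e^j(-1)-W_e^j(+1)=M_e^j(y).
\end{equation}
This is clear for $j=0$. Suppose that it holds for $j$. Then the values of the sum over the inputs at $s'=-1$ and at $s'=+1$ differ by $\sum_{e'}M^j_{e'}(y)$, which is an odd integer. So the sum is smaller, by at least one, at $s'=M_e^{j+1}(y)$. This choice of $s'$ attains the minimum for both values of $s$, which gives~\eqref{eq:minsum} for $j+1$.

Now let $e=(a,o)$ and $j\le R$. Stability gives $W_e^j(y_o)=0$. Hence $y_oM_e^j(y)=W_e^j(-y_o)$, which is nonincreasing in $j$. This proves (a). Also,
\[
y_o\sum_{a\in N_o}M^j_{(a,o)}(y)=\sum_{a\in N_o}W^j_{(a,o)}(-y_o)
\]
is the change in energy under a modification inside $B(o,R)$. It is therefore nonnegative, which proves (b).
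\end{proof}

\section{Influences}\label{sec:influences}

Fix $1/2<p_0<p_1<1$ and put $\delta=2p_0-1$. In this section $p\in[p_0,p_1]$, and all functions depend on finitely many coordinates of $x$. Write $x^{u+}$ and $x^{u-}$ for $x$ with its coordinate $u$ set to $+1$ and to $-1$. For a $\pm1$-valued function $f$, the coordinate $u$ is \emph{pivotal} if $f(x^{u+})\ne f(x^{u-})$. The \emph{influence} of $u$ and the \emph{total influence} are
\[
I_u(f)=\P_p(u\text{ is pivotal for }f),\qquad I(f)=\sum_uI_u(f).
\]

We use three basic facts. For monotone $f$, the Margulis--Russo formula~\cite[Chapter 8]{OD} states that $I(f)=\frac{d}{dp}\P_p(f=+1)$. Hence
\begin{equation}\label{eq:russo}
\int_{p_0}^{p_1}I(f)\,dp\le1 .
\end{equation}
For monotone fair $f$, by~\cite[Lemma 5.1]{MNT},
\begin{equation}\label{eq:dictator}
\P_p(f=-1)\le1-p .
\end{equation}
Finally, for any $f$ and $g$ we have
\begin{equation}\label{eq:close}
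|I_u(f)-I_u(g)|\le\P_p\big(f(x^{u+})\ne g(x^{u+})\big)+\P_p\big(f(x^{u-})\ne g(x^{u-})\big)\le\frac{\P_p(f\ne g)}{1-p_1}.
\end{equation}

The following is Friedgut's theorem~\cite{Friedgut}. We recall its proof, since we need to know which coordinates are retained.

\begin{lemma}\label{lem:junta}
For all $K,\eta>0$ there is a $\gamma=\gamma(K,\eta)\in(0,\eta]$, depending also on $p_1$, with the following property. If $I(f)\le K$, then $\P_p(f\ne g)\le\eta$ for some $\pm1$-valued $g$ that depends only on the coordinates in $J=\{u:I_u(f)\ge\gamma\}$.
\end{lemma}

\begin{proof}
Write $f=\sum_S\hat f(S)\chi_S$ in the orthonormal product basis for $\P_p$. The function
\[
\partial_uf=\sum_{S\ni u}\hat f(S)\chi_{S\setminus\{u\}}=\sqrt{p(1-p)}\,\big(f(x^{u+})-f(x^{u-})\big)
\]
is bounded by one, and vanishes unless $u$ is pivotal. Hence $\sum_S|S|\hat f(S)^2\le K$ and $\|\partial_uf\|_{4/3}^2\le I_u(f)^{3/2}$. By hypercontractivity~\cite[Chapter 10]{OD}, there is a $C=C(p_1)$ such that the part of degree at most $k$ of any function $h$ has squared $L^2$ norm at most $C^k\|h\|_{4/3}^2$. Therefore
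\[
\sum_{S\not\subseteq J}\hat f(S)^2\le\frac Kk+C^k\sum_{u\notin J}I_u(f)^{3/2}\le\frac Kk+C^k\gamma^{1/2}K .
\]
Choose $k$, and then $\gamma$, so that this is at most $\eta$. The left side equals $\|f-\E_p[f\mid x_J]\|_2^2$, so we may take $g$ to be the sign of $\E_p[f\mid x_J]$, with $g=+1$ where this vanishes.
\end{proof}

Next we show that a deep recursive majority has no influential coordinate, provided that each coordinate matters to at most two of its arguments.

\begin{lemma}\label{lem:block}
Consider a finite rooted tree with at most $\Lambda$ leaves, in which every internal node has an odd number of children. Suppose that every path from the root to a leaf contains at least $k$ nodes with three or more children. Attach a monotone fair function $f_\ell$ to each leaf $\ell$. Attach to each internal node the majority of the functions at its children, and let $f$ be the function at the root.

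Let $0<\eta\le\delta/(2\Lambda)$. Suppose that there are sets of coordinates $J_\ell$ such that
\begin{enumerate}
\item[(i)] $\P_p(f_\ell\ne g_\ell)\le\eta$ for some $\pm1$-valued $g_\ell$ that depends only on $J_\ell$;
\item[(ii)] $I_u(f_\ell)\le\eta$ for all $u\notin J_\ell$;
\item[(iii)] each coordinate belongs to at most two of the sets $J_\ell$.
\end{enumerate}
Then, for every coordinate $u$,
\[
I_u(f)\le\frac1{1-p_1}\Big(\frac4{k\delta^2}+3\Lambda\eta\Big).
\]
\end{lemma}

\begin{proof}
Fix a leaf $\ell$, and choose $k$ nodes with three or more children on the path from the root to $\ell$. The $i$th chosen node has $2r_i$ children off the path, for some $r_i\ge1$. Let $A_i$ be the event that at least $r_i$ of these children have the value $-1$, and let $A^\ell=A_1\cap\dots\cap A_k$. The function at every node is monotone and fair. So~\eqref{eq:dictator} and Markov's inequality give
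\[
\P_p(A_i)\le2(1-p)\le1-\delta .
\]

Define $A_i'$ in the same way, with $g_{\ell'}$ in place of $f_{\ell'}$ at every leaf $\ell'$. Outside an event of probability at most $\Lambda\eta$, we have $\one_{A_i}=\one_{A_i'}$ for all $i$. Thus $Z=\sum_i\one_{A_i'}$ has mean at most $k(1-\delta/2)$.

The events $A_i'$ are determined by disjoint sets of leaves. By (iii), each coordinate is relevant to at most two of them. So each nonempty $S$ has a nonzero coefficient in the expansion of at most two of the indicators $\one_{A_i'}$, and Parseval's identity gives
\[
\Var(Z)\le2\sum_i\Var(\one_{A_i'})\le k/2 .
\]
By Chebyshev's inequality $\P_p(Z=k)\le2/(k\delta^2)$, and hence
\begin{equation}\label{eq:open}
\P_p(A^\ell)\le\frac2{k\delta^2}+\Lambda\eta .
\end{equation}

Now suppose that $u$ is pivotal for $f$ at $x$. If $u$ is pivotal at an internal node, then it is pivotal at one of its children. So there is a leaf $\ell$ such that $u$ is pivotal at every node of the path to $\ell$. By monotonicity, all these nodes have the value $-1$ at $x^{u-}$. A node with $2r+1$ children and value $-1$ has at least $r$ children of value $-1$ off the path. Hence $x^{u-}\in A^\ell$.

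The leaves with $u\notin J_\ell$ contribute at most $\Lambda\eta$ to $I_u(f)$, by (ii). There are at most two other leaves, and each contributes at most
\[
\P_p(x^{u-}\in A^\ell)\le\frac{\P_p(A^\ell)}{1-p_1}.
\]
The lemma follows from~\eqref{eq:open}.
\end{proof}

Condition (iii) will come from the following count. Let $w$ be a nonnegative weight function on the vertices of a tree. Call a vertex $z$ an \emph{$m$-fork} of $w$ if deleting $z$ leaves at least three components of weight at least $m$.

\begin{lemma}\label{lem:forks}
For $m>0$, the number of $m$-forks of $w$ is at most $\frac1m\sum_vw(v)$.
\end{lemma}

\begin{proof}
Let $F$ be a finite nonempty set of $m$-forks. For each $z\in F$, select three edges leading from $z$ into components of weight at least $m$. The smallest subtree containing all the selected edges has at least $|F|$ vertices of degree three or more, and so it has at least $|F|+2$ leaves. Each leaf is the far endpoint of a selected edge, and the component beyond that edge has weight at least $m$. For distinct leaves these components are disjoint.
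\end{proof}

\section{Aggregation of information}\label{sec:aggregation}

In this section we prove Theorem~\ref{thm:unimodular} and Corollary~\ref{cor:finite}. We first deal with vertices of degree two.

\begin{lemma}\label{lem:branching}
Let $(G,o)$ be a $\Delta$-even tree that is almost surely not $\Z$. For every $k$ and $\eps>0$ there is a $D$ such that, with probability at least $1-\eps$, every self-avoiding path $o,v_1,\dots,v_D$ has at least $k$ vertices of degree four or more among $v_1,\dots,v_D$. If there are no vertices of degree two, one may take $D=k$.
\end{lemma}

\begin{proof}
Call an infinite ray \emph{bare} if its first vertex has degree at least four and all its other vertices have degree two. Let each vertex of degree two that lies on a bare ray send unit mass to the first vertex of that ray. Every vertex sends at most one unit, while the first vertex of a bare ray receives infinite mass. By mass transport and~\eqref{eq:ball}, there are almost surely no bare rays. Since $G\ne\Z$, every infinite ray therefore contains infinitely many vertices of degree at least four. By K\"onig's lemma, for almost every $(G,o)$ the stated property holds for all large $D$.
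\end{proof}

The following proposition is the heart of the proof. It says that local stability over an interval of biases forces the correct opinion.

\begin{proposition}\label{prop:main}
Let $(G,o)$ be a $\Delta$-even tree that is almost surely not $\Z$. Let $1/2<p_0<p_1<1$ and $0<\eps<1/2$. There are an integer $R$ and a $\beta>0$ such that, at any time $t$ for which
\begin{equation}\label{eq:hyp}
\frac1{p_1-p_0}\int_{p_0}^{p_1}\P_p\big(Y(t)\text{ is not $R$-stable at }o\big)\,dp\le\beta ,
\end{equation}
we have $\P_{p_1}(Y_o(t)=-1)\le(\Delta+6)\eps$. If there are no vertices of degree two, then $R$ and $\beta$ depend only on $\Delta,p_0,p_1$ and $\eps$.
\end{proposition}

\begin{proof}
Put $\kappa=1/(p_1-p_0)$ and $\delta=2p_0-1$, and let $\gamma(\cdot,\cdot)$ be the function from Lemma~\ref{lem:junta}. We choose constants in the following order. None of them depends on $t$.
\begin{enumerate}
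\item Let $K=\Delta\kappa/\eps$ and $\gamma_0=\gamma(K,\eps)$.
\item Choose $k$ with $4/(k\delta^2)<(1-p_1)\gamma_0/2$. Let $D$ be given by Lemma~\ref{lem:branching} for $k$ and $\eps$, and let $\Lambda=\Delta^{D+1}$.
\item Choose $\eta>0$ with $3\Lambda\eta\le\min\{\delta,(1-p_1)\gamma_0/2\}$. Let $K'=\Lambda\kappa/\eps$ and $\gamma_1=\gamma(K',\eta)$, and let $\theta=(1-p_1)\gamma_1/2$.
\item Choose an integer $L$ so large that $m=L\gamma_1/2$ satisfies $\Lambda\kappa/m\le\eps$.
\item Choose an integer $Q$ and a $\beta\in(0,\eps]$ with $\Lambda\Delta(1/Q+\beta)\le\eps\theta$. Let $R=QL+D$.
\end{enumerate}

Fix a time $t$ satisfying~\eqref{eq:hyp}, and write $M_e^j$ for $M_e^j(Y(t))$. Let $p$ be uniform on $[p_0,p_1]$, independently of the tree and the schedule. We write $\P$ and $\E$ for probability and expectation that include this choice. Call $\xi=(G,o,\omega,p)$ the \emph{environment}, and write $\P_\xi$ for the conditional law of $x$ given $\xi$. All influences are computed under $\P_\xi$, so they are functions of $\xi$.

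Given $(G,\omega)$, each $Y_v(t)$ and each $M_e^j$ is a monotone fair function of $x$ that does not depend on $p$. By~\eqref{eq:russo}, every such function $f$ satisfies
\begin{equation}\label{eq:avg}
\E\,[\,I(f)\mid G,o,\omega\,]\le\kappa .
\end{equation}

\medskip\noindent\emph{Step 1: a window of depths in which the messages are constant.}
For $0\le i<Q$, let $U_e^i$ be the event that $M_e^j$ is not constant on $iL\le j\le(i+1)L$. If $Y(t)$ is $R$-stable at $o$, then by Lemma~\ref{lem:messages}(a), for each $a\in N_o$ at most one of the events $U^i_{(a,o)}$ occurs. Together with~\eqref{eq:hyp}, this gives
\[
\sum_{i=0}^{Q-1}\E\sum_{a\in N_o}\one\big\{U^i_{(a,o)}\big\}\le\Delta+Q\Delta\beta .
\]
Hence there is a deterministic $i$ such that
\begin{equation}\label{eq:window}
\E\sum_{a\in N_o}\one\big\{U^i_{(a,o)}\big\}\le\Delta(1/Q+\beta).
\end{equation}
Fix this $i$, and put $r=iL$ and $U_e=U_e^i$.

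Let $\mathcal L$ be the set of directed edges $(a,b)$ with $a$ at distance $D+1$ from $o$ and $b$ at distance $D$ from $o$. Then $|\mathcal L|\le\Lambda$. For $a\in N_o$, write $f_a=M^{r+D}_{(a,o)}$. This is a recursive majority of depth $D$ whose arguments are among the messages $M_e^r$, $e\in\mathcal L$.

\medskip\noindent\emph{Step 2: forks are rare.}
For each vertex $u$ define a weight function
\[
w_u(v)=I_u(Y_v(t)).
\]
By mass transport and~\eqref{eq:avg},
\[
\E\sum_vw_o(v)=\E\sum_uw_u(o)=\E\,I(Y_o(t))\le\kappa .
\]
A second application of mass transport, followed by Lemma~\ref{lem:forks}, gives
\begin{equation}\label{eq:forks}
\E\,\big|\{u: o\text{ is an $m$-fork of }w_u\}\big|=\E\,\big|\{z:z\text{ is an $m$-fork of }w_o\}\big|\le\kappa/m .
\end{equation}

\medskip\noindent\emph{Step 3: good environments.}
Call $\xi$ \emph{good} if the following hold.
\begin{enumerate}
\item[(G1)] $I(f_a)\le K$ for all $a\in N_o$.
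\item[(G2)] $I(M_e^r)\le K'$ for all $e\in\mathcal L$.
\item[(G3)] $\P_\xi(U_e)\le\theta$ for all $e\in\mathcal L$.
\item[(G4)] No vertex of $B(o,D)$ is an $m$-fork of any $w_u$.
\item[(G5)] Every self-avoiding path $o,v_1,\dots,v_D$ has at least $k$ vertices of degree four or more among $v_1,\dots,v_D$.
\end{enumerate}
Each condition fails with probability at most $\eps$. For (G1) and (G2), this follows from~\eqref{eq:avg} and Markov's inequality. For (G3), by~\eqref{eq:ball} and~\eqref{eq:window},
\[
\E\sum_{e\in\mathcal L}\P_\xi(U_e)\le\Lambda\Delta(1/Q+\beta)\le\eps\theta ,
\]
and Markov's inequality applies again. By~\eqref{eq:ball} and~\eqref{eq:forks}, (G4) fails with probability at most $\Lambda\kappa/m\le\eps$. For (G5), it is the choice of $D$. So $\xi$ is good with probability at least $1-5\eps$. In Steps 4 and 5 we fix a good $\xi$.

\medskip\noindent\emph{Step 4: each initial opinion influences at most two branches.}
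For $e\in\mathcal L$, let
\[
J_e=\{u:I_u(M_e^r)\ge\gamma_1\}.
\]
Let $e=(a,b)\in\mathcal L$ and $u\in J_e$. By (G3) and~\eqref{eq:close}, for every $j$ with $r\le j\le r+L$,
\[
I_u(M_e^j)\ge\gamma_1-\frac{\theta}{1-p_1}=\frac{\gamma_1}2 .
\]
If $u$ is pivotal for $M_e^j$, then it is pivotal for $Y_v(t)$ for some $v$ behind $e$ at distance exactly $j$ from $a$. So these vertices have total $w_u$-weight at least $\gamma_1/2$. Summing over $j$, the vertices behind $e$ have $w_u$-weight at least $m$.

Suppose that $u\in J_e$ for three different edges $e=(a_1,b_1),(a_2,b_2),(a_3,b_3)$ of $\mathcal L$. The vertices $a_1,a_2,a_3$ are distinct and lie at distance $D+1$ from $o$. The three paths joining them in pairs therefore meet in a vertex $z\in B(o,D)$. The sets of vertices behind the three edges lie in three different components of $G\setminus\{z\}$. Thus $z$ is an $m$-fork of $w_u$, contrary to (G4). So each $u$ belongs to at most two of the sets $J_e$.

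\medskip\noindent\emph{Step 5: the messages into the root are correct.}
Fix $a\in N_o$. We apply Lemma~\ref{lem:block} to $f_a$, with the messages $M_e^r$ at the leaves. The assumption on paths is (G5). Condition (i) follows from (G2) and Lemma~\ref{lem:junta}, condition (ii) holds because $\gamma_1\le\eta$, and condition (iii) is Step 4. Hence, for every $u$,
\[
I_u(f_a)\le\frac1{1-p_1}\Big(\frac4{k\delta^2}+3\Lambda\eta\Big)<\gamma_0 .
\]
Now apply Lemma~\ref{lem:junta} to $f_a$, using (G1). No coordinate has influence $\gamma_0$ or more, so $f_a$ differs from a constant with probability at most $\eps$. Since $\eps<1/2$, inequality~\eqref{eq:dictator} shows that the constant is $+1$. That is, $\P_\xi(f_a=-1)\le\eps$.

\medskip
Finally, $r+D\le R$. By Lemma~\ref{lem:messages}(b), if $Y_o(t)=-1$ then either $Y(t)$ is not $R$-stable at $o$, or $f_a=-1$ for some $a\in N_o$. Therefore
\[
\P(Y_o(t)=-1)\le\beta+5\eps+\Delta\eps\le(\Delta+6)\eps .
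\]
The left side is the average over $[p_0,p_1]$ of the nonincreasing function $p\mapsto\P_p(Y_o(t)=-1)$. So the same bound holds at $p=p_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unimodular}]
We may assume that $p<1$. Fix $1/2<q_0<q_1<p$ and $0<\eps<1/2$. We use Proposition~\ref{prop:main} twice: first to find one time at which the energy is small, and then to handle all later times.

Let $R$ and $\beta$ be given by the proposition for the interval $[q_1,p]$ and $\eps$. Choose $\eps'\in(0,1/2)$ with
\[
2\Delta^{R+2}(\Delta+6)\eps'\le\beta .
\]
Let $R'$ and $\beta'$ be given by the proposition for the interval $[q_0,q_1]$ and $\eps'$.

Average Lemma~\ref{lem:stable} over $[q_0,q_1]$. This shows that there is an integer time $s\le C(\Delta,R')/\beta'$ at which~\eqref{eq:hyp} holds for this interval, with $R'$ and $\beta'$. By the proposition and monotonicity,
\[
\P_q(Y_o(s)=-1)\le(\Delta+6)\eps'\qquad\text{for all } q\ge q_1 .
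\]
Every disagreeing edge has an endpoint with opinion $-1$, so mass transport gives $H_q(s)\le2\Delta(\Delta+6)\eps'$. By Lemma~\ref{lem:energy}, the same bound holds for $H_q(t)$ at all times $t\ge s$.

A configuration that is not $R$-stable at $o$ has a disagreeing edge with an endpoint in $B(o,R)$. So, by~\eqref{eq:ball}, for all $q\ge q_1$ and $t\ge s$,
\[
\P_q\big(Y(t)\text{ is not $R$-stable at }o\big)\le\Delta^{R+1}H_q(t)\le\beta .
\]
The proposition, applied to $[q_1,p]$, and~\eqref{eq:XY} now give
\[
\P_p(X_o(t)=-1)\le2(\Delta+6)\eps\qquad\text{for all } t\ge C(\Delta,R')/\beta' .
\]
If there are no vertices of degree two, then $R'$ and $\beta'$ depend only on $\Delta,q_0,q_1,p$ and $\eps$. This proves the uniformity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
By Theorem~\ref{thm:unimodular}, there is a $t_0$ such that $\P_p(X_o(t)=-1)\le\eps$ for all $t\ge t_0$ and all $\Delta$-even trees without vertices of degree two. Fix $t\ge t_0$. Since the degrees are bounded, every subsequence of $(G_n)$ has a further subsequence that converges locally, and the limit is such a tree. By finite speed of propagation, $\E_p|S_t|/|V_n|$ converges along this subsequence to the value of $\P_p(X_o(t)=-1)$ on the limit.
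\end{proof}

\section{Convergence to unanimity}\label{sec:unanimity}

In this section the graphs are $d$-regular, with $d\ge4$ even. It remains to show that a small set of wrong opinions dies out.

\subsection{Expanders and random regular graphs}

For $S\subseteq V$, let $j_v(S)=|N_v\cap S|$. Let $g_v(S)$ be the probability that an update gives $v$ the opinion $-1$ when $S$ is the set of voters with that opinion. It equals $0$, $1/2$ or $1$ according to whether $j_v(S)$ is less than, equal to or greater than $d/2$. Call a graph on $n$ vertices \emph{$(\alpha,\rho)$-contracting} if
\[
\sum_{v}g_v(S)\le\rho|S|\qquad\text{whenever } |S|\le\alpha n .
\]

\begin{lemma}\label{lem:contract}
\begin{enumerate}
\item[(a)] For each $\lambda<d/2$ there are $\alpha>0$ and $\rho<1$ such that every $d$-regular $\lambda$-expander is $(\alpha,\rho)$-contracting.
\item[(b)] There is an $\alpha=\alpha(d)>0$ such that a uniformly random $d$-regular graph is $(\alpha,3/4)$-contracting with probability tending to one.
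\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $U=\{v:j_v(S)\ge d/2\}$. As in~\cite[Section 6]{MNT}, the expander mixing lemma gives
\[
\frac d2|U|\le\sum_{v\in U}j_v(S)\le\frac{d|S||U|}n+\lambda\sqrt{|S||U|}.
\]
If $|S|\le\alpha n$ with $\alpha<1/2$, it follows that
\[
\sum_vg_v(S)\le|U|\le\Big(\frac{\lambda/d}{1/2-\alpha}\Big)^2|S| .
\]
The factor is less than one when $\alpha$ is small.

(b) Put $\zeta=1/(d+2)$. We use the standard fact (see~\cite[Section 4.6]{HLW}) that for some $\alpha'>0$, with probability tending to one, every set $A$ of at most $\alpha'n$ vertices spans at most $(1+\zeta)|A|$ edges. Indeed, in the configuration model, the expected number of sets of size $s\le n/4$ that violate this is at most
\[
\Big(\frac{en}s\Big)^s\,2^{ds}\Big(\frac{2s}n\Big)^{(1+\zeta)s}=\Big(C_d\,(s/n)^\zeta\Big)^s .
\]
The sum over $1\le s\le\alpha'n$ tends to zero if $\alpha'$ is small, and the configuration model is simple with probability bounded away from zero.

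Let $\alpha=\alpha'/(1+d/2)$ and $|S|\le\alpha n$. The set $U=\{v:j_v(S)\ge2\}$ has $|U|\le d|S|/2$, so $|S\cup U|\le\alpha'n$. The sum $\sum_{v\in U}j_v(S)$ counts only edges inside $S\cup U$, and counts an edge twice only if it lies inside $S\cap U$. Hence
\[
\sum_{v\in U}j_v(S)\le(1+\zeta)\big(|S\cup U|+|S\cap U|\big)=(1+\zeta)\big(|S|+|U|\big).
\]
Since $d\ge4$, we have $g_v(S)=0$ for $v\notin U$, and $g_v(S)\le(j_v(S)-1)/2$ for $v\in U$. Therefore
\[
\sum_vg_v(S)\le\frac12\big((1+\zeta)|S|+\zeta|U|\big)\le\frac12\Big(1+\zeta+\frac{\zeta d}2\Big)|S|=\frac34|S| .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:expander}]
By Lemma~\ref{lem:contract}, up to an event of probability $o(1)$ we may assume that $G_n$ is $(\alpha,\rho)$-contracting, for some fixed $\alpha>0$ and $\rho<1$. The graphs converge locally to $\T_d$. So by Theorem~\ref{thm:unimodular}, for any $\eps>0$ there is a fixed time $t_0$ with $\E_p|S_{t_0}|\le(\eps+o(1))n$.

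Let $\tau$ be the first time $t\ge t_0$ at which $|S_t|>\alpha n$. In the synchronous case, the conditional mean of $|S_{t+1}|$ given the past is $\sum_vg_v(S_t)$. In the asynchronous case, the drift of $|S_t|$ is $\sum_vg_v(S_t)-|S_t|$. Since $\rho\le e^{-(1-\rho)}$, in both cases
\[
e^{(1-\rho)(t\wedge\tau-t_0)}\,|S_{t\wedge\tau}|,\qquad t\ge t_0,
\]
is a nonnegative supermartingale. It follows that
\[
\P_p(\tau<\infty)\le\frac\eps\alpha+o(1)\qquad\text{and}\qquad\P_p(\tau>t,\ S_t\ne\emptyset)\le ne^{-(1-\rho)(t-t_0)} .
\]
Take $t=\lceil2\log n/(1-\rho)\rceil$. Then $\P_p(S_t\ne\emptyset)\le\eps/\alpha+o(1)$. Since $\eps$ is arbitrary and unanimity is absorbing, the theorem follows.
\end{proof}

\subsection{The infinite tree}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
For the dynamics on $\T_d$, put
\[
a(t)=\P_p(X_o(t)=-1),\qquad b(t)=\E_p\,g_o(S_t).
\]
Fix $t$, and run the same dynamics on a random $d$-regular graph with $n$ vertices. For any fixed radius, the balls around two uniformly chosen vertices are disjoint trees with probability tending to one. By finite speed of propagation and a second moment computation,
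\[
\frac{|S_t|}n\to a(t)\qquad\text{and}\qquad\frac1n\sum_vg_v(S_t)\to b(t)
\]
in probability as $n\to\infty$. Let $\alpha$ be as in Lemma~\ref{lem:contract}(b). That lemma then shows that $b(t)\le\frac34a(t)$ whenever $a(t)<\alpha$. By Theorem~\ref{thm:unimodular}, this is the case for all sufficiently large $t$.

In the synchronous dynamics $a(t+1)=b(t)$, and in the asynchronous dynamics $a'(t)=b(t)-a(t)$. In either case we obtain $a(t)\le Ce^{-t/4}$ for some $C=C(d,p)$.

The expected number of updates at which $o$ takes the opinion $-1$ is $\sum_tb(t)$ in the synchronous case and $\int_0^\infty b(t)\,dt$ in the asynchronous case. It is therefore finite. Since $o$ updates infinitely often, almost surely $X_o(t)=+1$ for all large $t$. The same holds simultaneously for all of the countably many voters.
\end{proof}

\end{document}
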